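\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\def\A{\mathbb A}\def\R{\mathbb R}\def\T{\mathbb T}\def\Z{\mathbb Z}\def\Sp{\mathbb S^2}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rot}{rot}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{claim}[proposition]{Claim}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{coralph}[theoalph]{Corollary}
\newtheorem{defalph}[theoalph]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\begin{document}
\title{Birkhoff attractors without chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}
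\maketitle

\begin{abstract}
\noindent We describe the Birkhoff attractor of an area-contracting map of the annulus when the dynamics is not chaotic. No twist condition, dominated splitting or smallness of the Jacobian is assumed. If the map is $C^2$ and the attractor has no periodic point, we prove that it is semi-conjugate to an irrational rotation, with connected fibers, almost all of which are points. If the map is $C^\infty$ and the attractor is an indecomposable continuum, we prove that the map has positive entropy. In particular, dissipative surface maps without periodic points are uniquely ergodic, and the pseudo-circle is not the attractor of any smooth dissipative map of the annulus.
\end{abstract}

\section{Introduction}

A map of the annulus which contracts area and pushes both boundary circles inward has a smallest invariant continuum separating these circles. Birkhoff \cite{Bir} discovered that this set, now called the Birkhoff attractor, can be very far from a curve. This paper asks how wild it can be in the absence of chaos.

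The classical theory deals with attractors whose points rotate at different speeds. Such an attractor is indecomposable, that is, it is not the union of two proper subcontinua \cite{Ch,BG}. It contains periodic orbits of all intermediate rational speeds \cite{LC,BG}, and the map has a horseshoe \cite{PPS}. Bernardi, Florio and Leguil \cite{BFL} proved that this is the generic situation for convex billiards with weak dissipation. For strong dissipation and pinched curvature, they found a normally contracted circle instead. Thus topological and dynamical complexity agree at both ends of the range of dissipation. In between lie the attractors with a single rotation number and no normal contraction, such as those met when an invariant circle breaks down. They raise two basic questions.
\begin{itemize}
\item[--] If the rotation number is irrational, is the motion quasi-periodic?
\item[--] Can the attractor be indecomposable while the entropy vanishes?
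\end{itemize}

Without area contraction, the answers are as bad as possible. Handel \cite{Ha} built a $C^\infty$ diffeomorphism with an attracting minimal pseudo-circle, a continuum all of whose subcontinua are indecomposable. Its dynamics is not semi-conjugate to a rotation; see also Herman \cite{He}. J\"ager and Koropecki \cite{JK} obtained a semi-conjugacy under the \emph{assumption} that the continuum is decomposable, and they gave a $C^\infty$ example in which no fiber is a point. Boro\'nski and Oprocha \cite{BO} realized the pseudo-circle as a Birkhoff-like attractor of a homeomorphism.

The positive results known to us need more than area contraction. Pujals and Sambarino \cite{PS} assume a dominated splitting; their theory is applied to billiards in \cite{MPS}. Crovisier and Pujals \cite{CP} assume that stable manifolds reach the boundary of the domain. Under that hypothesis, called mild dissipation, Crovisier, Pujals and Tresser \cite{CPT} described the maps of the disc with zero entropy.

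We answer both questions using area contraction and smoothness alone. Let $\T:=\R/\Z$ and $\A:=\T\times[-1,1]$.

\begin{defalph}
A \emph{dissipative map} is an orientation-preserving $C^1$ embedding $f\colon\A\to\mathrm{int}(\A)$, homotopic to the identity, whose Jacobian with respect to some smooth area form is everywhere less than $1$. Its \emph{global attractor} is $\Lambda^0:=\bigcap_{n\geq0}f^n(\A)$. The complement of $\Lambda^0$ has two components $U^-,U^+$, and the \emph{Birkhoff attractor} is $\Lambda:=\overline{U^-}\cap\overline{U^+}$.
\end{defalph}

Our first result, proved in Section \ref{s.irr}, extends Poincar\'e's theorem on circle homeomorphisms to Birkhoff attractors.

\begin{theoalph}\label{t.irr}
Let $f$ be a $C^2$ dissipative map whose Birkhoff attractor $\Lambda$ contains no periodic point. There exist an irrational number $\alpha$ and a continuous map $H\colon\Lambda\to\T$ with $H\circ f=H+\alpha$, such that the following assertions hold.
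\begin{enumerate}
\item Every fiber of $H$ is connected. In particular, $\Lambda$ is decomposable.
\item For a suitable lift of $f$, the horizontal displacement after $n$ iterates differs from $n\alpha$ by a bounded amount, uniformly on $\Lambda$.
\item For Lebesgue-almost every $\theta\in\T$, the fiber $H^{-1}(\theta)$ is a point. Hence $\Lambda$ carries a unique invariant probability measure $\nu$, and $(f,\nu)$ is isomorphic to the rotation by $\alpha$.
\item If $f$ has no periodic point in $\A$, every forward orbit in $\A$ equidistributes to $\nu$.
\end{enumerate}
\end{theoalph}

The annulus is the only place where such dynamics can live, so we get a statement on arbitrary surfaces.

\begin{coralph}\label{c.surf}
Let $S$ be a compact connected orientable surface with boundary, and let $f\colon S\to\mathrm{int}(S)$ be an area-contracting $C^2$ embedding without periodic points. Then $f$ is uniquely ergodic. Moreover, some iterate of $f$ sends $S$ into an annulus on which Theorem \ref{t.irr} applies to this iterate.
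\end{coralph}

Our second result, proved in Section \ref{s.ind}, holds whatever the rotation number. A continuum is \emph{periodic} if some iterate of $f$ sends it onto itself. Indecomposable continua are understood to have more than one point.

\begin{theoalph}\label{t.ind}
Let $f$ be a $C^\infty$ dissipative map with zero topological entropy.
\begin{enumerate}
\item The Birkhoff attractor $\Lambda$ contains no periodic indecomposable continuum. In particular, $\Lambda$ itself is decomposable.
\item Either $\Lambda$ is as in Theorem \ref{t.irr}, or every minimal subset of $\Lambda$ is a periodic orbit or an extension of an odometer.
\end{enumerate}
\end{theoalph}

A one-dimensional counterpart of the first item, for piecewise monotone graph maps, is due to Barge and Diamond \cite{BD}.

\begin{coralph}
\begin{enumerate}
\item The global attractor of a $C^\infty$ dissipative map is never a pseudo-circle.
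\item Consider a dissipative billiard map in the sense of \cite[Definition A]{BFL}, with $C^\infty$ table and $C^\infty$ dissipation. If its Birkhoff attractor is indecomposable, then the map has a horseshoe.
\end{enumerate}
\end{coralph}

\begin{proof}
By Katok \cite{Ka}, positive entropy gives a horseshoe, whose unstable arcs lie in $\Lambda^0$. If $\Lambda^0$ were a pseudo-circle, it would equal $\Lambda$, be indecomposable and contain no arc. This contradicts Theorem \ref{t.ind}. For the second item, apply Theorem \ref{t.ind} to the billiard map restricted to $\T\times[-c,c]$, with $c<1$ close to $1$.
\end{proof}

\begin{remark}
We do not claim that $H$ is injective, nor that the horseshoe above lies in $\Lambda$ when $\Lambda\neq\Lambda^0$. The $C^\infty$ hypothesis in Theorem \ref{t.ind} serves to apply theorems of Yomdin and Takens.
\end{remark}

The main new tool is Proposition \ref{p.capture}. Along the orbits we consider, nearby points separate subexponentially, while area decreases exponentially. Take a continuum which meets both sides of a local stable leaf, and close it up by a short arc across the leaf. The enclosed area collapses long before the arc has grown. This forces the continuum much closer to the leaf, and the argument can be restarted. So the continuum is dragged along the orbit forever, \emph{even if it never crosses the stable manifold}. This replaces both domination and mild dissipation.

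For Theorem \ref{t.ind} we also use the structure theory of Le Calvez and Tal \cite{LT}, and a study of cycles of periodic points carried out in Section \ref{s.cyc}. Two computational lemmas are proved in Appendix \ref{app}.

\section{Preliminaries on dissipative maps}

Let $f$ be a $C^2$ dissipative map. We extend it to a diffeomorphism of $\Sp$ by adding two discs, with sources $s^\pm$. We let $U^\pm$ also denote the two components of $\Sp\setminus\Lambda^0$, which are the backward basins of $s^\pm$. Since $\Lambda^0$ has zero area, $U^-\cup U^+$ is dense.

A tilde denotes a lift or a full preimage in the strip $\tilde\A=\R\times[-1,1]$, and $F$ is a lift of $f$. The \emph{width} of a subset of $\tilde\A$ is the diameter of its image under the first projection $\pi_1$. Measures are probability measures. Two points are \emph{asymptotic} if the distance between their forward iterates tends to zero.

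\subsection{Topology of the attractors}

Adding the two ends $\pm\infty$ to $\tilde\A$ gives a closed disc. Let $\hat\Lambda:=\tilde\Lambda\cup\{\pm\infty\}$.

\begin{lemma}\label{l.top}
\begin{enumerate}
\item The intersection of two subcontinua of $\Lambda^0$ has at most two components. If it has two, their union contains $\Lambda$.
\item For every open disc $B$ meeting $\Lambda$, some path joins the two boundary circles of $\A$ and meets $\Lambda^0$ only inside $B$.
\item The set $\hat\Lambda$ is a continuum. No proper subcontinuum contains both ends, and any two subcontinua have connected intersection.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Mayer--Vietoris sequence and Alexander duality, if the intersection of two continua of $\Sp$ has at least $k$ components, then so does the complement of their union. As $U^-\cup U^+$ is dense, the complement of a closed subset of $\Lambda^0$ has at most two components. It has only one if the subset misses a point of $\Lambda$. This gives the first item. The second holds because $B$ meets both $U^-$ and $U^+$.

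The set $\tilde\Lambda$ separates the two boundary lines, so $\hat\Lambda$ contains a continuum joining the ends. By the second item, any such continuum is dense in $\hat\Lambda$, hence equal to it. Finally, view the closed disc as a subset of the plane. No closed subset of $\hat\Lambda$ separates the plane, since $\tilde U^\pm$ are connected, reach the boundary of the disc and have dense union in it.
\end{proof}

We use two classical facts. First, proper subcontinua of an indecomposable continuum are nowhere dense in it \cite{Ku}. Second, by Barge and Gillette \cite{BG}, each rational number in the convex hull of the rotation set of $\Lambda$ is realized by a periodic orbit in $\Lambda$. So if $\Lambda$ has no periodic point, there is an irrational $\alpha$ such that
\begin{equation}\label{e.rot}
\frac{\pi_1\circ F^n-\pi_1}{n}\longrightarrow\alpha\quad\text{uniformly on }\tilde\Lambda,\text{ as }n\to\pm\infty\,.
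\end{equation}

\subsection{Neutral sets}

\begin{definition}
A non-empty compact invariant set $K\subset\Lambda^0$ is \emph{neutral} if it has no periodic point and the larger Lyapunov exponent of each ergodic measure on $K$ is zero.
\end{definition}

\begin{lemma}\label{l.neutral}
Let $K$ be a non-empty compact invariant set without periodic points.
\begin{enumerate}
\item The points asymptotic to a given point form a null set for every measure on $K$ which is invariant under an iterate of $f$.
\item If $f$ has zero entropy, or if $K$ is connected, then $K$ is neutral.
\end{enumerate}
\end{lemma}

\begin{proof}
If the first item failed, Poincar\'e recurrence would give a point of $K$ asymptotic to one of its iterates. Its orbit would accumulate on a periodic point.

We now use Katok's results \cite{Ka}; see also the supplement of \cite{KH}. An ergodic measure with two negative exponents is carried by a sink. A non-atomic hyperbolic measure forces positive entropy. It remains to exclude such a measure when $K$ is connected.

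Local stable and unstable manifolds are null sets, by the argument above. Hence a typical point $x$ of a Pesin block is approached on both sides by stable, and also by unstable, local manifolds of other typical points of the block. By Katok's closing lemma, these are limits of local invariant manifolds of periodic saddles. So $x$ lies inside arbitrarily small quadrilaterals bounded by invariant manifolds of periodic points. The continuum $K$ meets the boundary of one of them, and therefore contains a periodic point.
\end{proof}

\subsection{Tools for zero entropy}

The results of this subsection are only needed for Theorem \ref{t.ind}.

\begin{lemma}\label{l.growth}
Let $f$ be $C^\infty$ and let $g$ be an iterate of $f$. Let $\mathcal F$ be a family of arcs in $\A$ or $\tilde\A$, with diameters bounded below, which contains a smooth arc. Assume that, for some $N$, each arc of $\mathcal F$ has two subarcs with disjoint interiors, each sent to an arc of $\mathcal F$ by some $g^n$ with $1\leq n\leq N$. Then $f$ has positive entropy.
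\end{lemma}

\begin{proof}
Split a smooth arc $k$ times. At least $2^k/(kN)$ of the pieces reach $\mathcal F$ at a common time $n\in[k,kN]$. So the lengths of the iterates of the arc have a positive exponential growth rate. By Yomdin \cite{Yo}, this rate is at most the entropy.
\end{proof}

For a homeomorphism $g$, write $x\to y$ if each neighborhood of $x$ has a positive iterate meeting any given neighborhood of $y$. The \emph{Birkhoff class} of $x$ is the set of points lying on a finite cycle $x\to\dots\to x$. We use the following results, numbered as in the arXiv version of \cite{LT}.

\begin{theorem}[Le Calvez--Tal]\label{t.LT}
Let $g$ be an orientation-preserving homeomorphism of $\Sp$ with zero entropy, and let $M$ be an infinite minimal set, if there is one.
\begin{enumerate}
\item \emph{(Theorems A and B.)} Given two fixed points $z_0\neq z_1$, all points of $M$ have the same rotation number $\rot(z_0,z_1)\in\T$ in the annulus $\Sp\setminus\{z_0,z_1\}$.
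\item \emph{(Proposition H.)} If $g$ has at least three periodic points and a Birkhoff class contains two fixed points, then some iterate of $g$ fixes all recurrent points of that class.
\item \emph{(Proposition K.)} One of the following holds.
\begin{itemize}
\item[--] The set $M$ is \emph{infinitely renormalizable}: it is covered by nested families of disjoint, cyclically permuted open discs, with periods tending to infinity. It is then an extension of an odometer.
\item[--] The set $M$ is \emph{of irrational type}: after replacing $g$ by an iterate and $M$ by a minimal subset, $\rot(z_0,z_1)$ is irrational for two fixed points $z_0,z_1$.
\end{itemize}
\end{enumerate}
\end{theorem}

A \emph{vertex} of an iterate $g$ of $f$ is a fixed point of $g$ in $\Lambda^0$ with eigenvalues $0<\mu_1<1\leq\mu_2$. By area contraction, each periodic point of $\Lambda^0$ is a sink or a vertex of some iterate.

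\begin{corollary}\label{c.class}
Assume that $f$ has zero entropy. Let $\mathcal B$ be the Birkhoff class of a vertex $p$ of $g$. Then all positively or negatively recurrent points of $\mathcal B$ are vertices of one iterate of $g$.
\end{corollary}

\begin{proof}
Blow up $p$ to its circle of directions. The induced map is the time-one map of a flow with two attracting and two repelling points. Fill the circle with a disc, and extend the flow so that two disjoint interior orbits lead from the attracting points to the two repelling points. The new homeomorphism has zero entropy. The whole circle lies in one Birkhoff class, which therefore contains $\mathcal B\setminus\{p\}$. Apply Theorem \ref{t.LT}(2) to this homeomorphism and to its inverse. Finally, $\mathcal B$ contains no sink or source.
\end{proof}

\section{Continua near a stable leaf}

Throughout this section, $K$ is a neutral set, and we use the standard metric and area of $\A$. Choose $b<1$ such that $\det Df^n\leq b^n$ for large $n$. Since the larger exponents vanish, $\frac1n\log\max_K\|Df^n\|\to0$; see \cite{Sch}. So for $N$ large, $g:=f^N$ and $a:=b^{-N/200}$ satisfy
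\begin{equation}\label{e.const}
a\geq2,\qquad \|Dg\|\leq a\ \text{ on }K,\qquad \det Dg\leq a^{-200}\ \text{ on }\A\,.
\end{equation}
We also write $g$ for the lift $F^N$. A point $w\in K$ is \emph{good} if some unit vector $v$ satisfies $\|Dg^n(w)v\|\geq a^{-n}$ for all $n\geq0$.

Good points have measure at least $\frac12$ for every $g$-invariant measure on $K$. Indeed, let $E$ be the Oseledets direction with exponent zero. The function $\log a-\log\|Dg|_E\|$ is non-negative, with mean $\log a$. By the maximal ergodic inequality, the set where one of its Birkhoff averages exceeds $2\log a$ has measure at most $\frac12$.

\begin{lemma}\label{l.charts}
There exist $\delta,C>0$ with the following property. For each good point $w$ and each $n\geq0$, there are $C^1$ coordinates $(\xi,\eta)$ centered at $g^n(w)$, measurable in $w$, whose squares $S_n:=\{|\xi|,|\eta|\leq\delta\}$ embed in $\A$ and satisfy:
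\begin{enumerate}
\item $S_n$ has diameter at most $Ca^{-10n}$, and the coordinates multiply area by $a^{30n}$;
\item read from $S_n$ to the next coordinates, $g$ multiplies $\xi$ by a factor in $[1,a^{16}]$, takes values in $\{|\eta|\leq\delta/2\}$, and sends graphs $\eta(\xi)$ of slope at most $1$ to such graphs;
\item for fixed $n$, the coordinates are bi-Lipschitz uniformly in $w$, and the direction of the arc $W(w):=\{\xi=0\}\cap S_0$ varies by less than $1/100$.
\end{enumerate}
\end{lemma}

\begin{proof}
See Appendix \ref{app}.
\end{proof}

We call $W(w)$ the \emph{leaf} of $w$. Its $n$-th iterate lies in $S_n$, so good points whose leaves meet are asymptotic. Given a small $\rho>0$, the \emph{sides} of $w$ are the open sets $B(w,\rho)\cap\{\pm\xi>0\}$. A subset of $\tilde\A$ \emph{straddles} $w$ if it meets both sides of one lift of $w$.

\begin{proposition}\label{p.capture}
There is $\rho>0$ such that the following holds. If a continuum $Y\subset\tilde\A$ meets both sides of a lift $\tilde w$ of a good point, then
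\[
\dist\big(g^n(Y),g^n(\tilde w)\big)\leq Ca^{-10n},\qquad\forall\,n\geq0\,.
\]
\end{proposition}

\begin{proof}
Lift the squares along the orbit of $\tilde w$, and consider the property
\[
(\ast_m)\qquad g^m(Y)\text{ contains points }y_-,y_+\in S_m\text{ with }0<\pm\xi(y_\pm)\leq a^{-20m}.
\]
Let $m_0$ be a large integer, independent of $w$ and $Y$. If $\rho$ is small, then $(\ast_{m_0})$ holds and $g^n(Y)$ meets $S_n$ for $n\leq m_0$. It suffices to show, for $m\geq m_0$, that $(\ast_m)$ implies $(\ast_{2m})$ and that $g^n(Y)$ meets $S_n$ for $m\leq n\leq2m$.

Join $y_-$ to $y_+$ by an arc $P\subset S_m$ made of two horizontal segments and a segment of the axis $\{\xi=0\}$. During the next $m$ iterations we have $|\xi|\leq a^{-4m}<\delta$ on its images, so they stay in the squares. In particular, $g^n(Y)$ meets $S_n$ for $m\leq n\leq2m$. The arc $g^m(P)$ consists of a segment of the axis and of two graphs of slope at most $1$, one on each side.

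We look for a new point $y_+$; the case of $y_-$ is symmetric. Set $r:=a^{-40m}/4$. If $\xi(g^m(y_+))\leq4r$, we take $g^m(y_+)$. Otherwise, let $B\subset S_{2m}$ be the coordinate disc of radius $r$ centered at the point of $g^m(P)$ where $\xi=2r$. It is enough to show that $B$ meets $g^{2m}(Y)$.

Assume that it does not. Then the two open quarter-discs of $B$ around its vertical diameter avoid the compact set
\[
X:=g^m\big(P\cup g^m(Y)\big)\subset g^m(\tilde\A)\,.
\]
They lie in different components of $\R^2\setminus X$. If not, some closed curve would cross $g^m(P)$ exactly once and avoid $g^{2m}(Y)$. It would separate the two ends of $g^m(P)$, which both belong to the continuum $g^{2m}(Y)$.

Hence one of the quarter-discs lies in a bounded component of $\R^2\setminus X$. Such a component is contained in $g^m(\tilde\A)$, because the complement of this set has only unbounded components. So the quarter-disc projects injectively into $g^m(\A)$. Its area is $\frac\pi4r^2a^{-60m}=\frac{\pi}{64}a^{-140m}$, while by \eqref{e.const} the area of $g^m(\A)$ is at most $2a^{-200m}$. This is impossible if $m_0$ is large.
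\end{proof}

From now on, $\rho$ is fixed by Proposition \ref{p.capture}.

\begin{lemma}\label{l.typical}
Let $\nu$ be a $g$-invariant measure on $K$. For $\nu$-almost every good point $y$, and every $z\in B(y,\rho/2)\setminus W(y)$, there is a set of positive measure of good points $w$ such that $y$ and $z$ lie on opposite sides of $w$.
\end{lemma}

\begin{proof}
By Lusin's theorem, it is enough to work on a compact set $P$ of good points on which the coordinates on $S_0$ vary continuously. We take $P$ so small that, in a rectangle around it, all its leaves are graphs over the vertical side. Let $\tau(w)$ be the abscissa of $W(w)$ at mid-height. By Lemma \ref{l.neutral}, the points of $P$ whose leaves meet a given leaf form a null set. In particular, the level sets of $\tau$ are null.

Let $O$ range over a countable basis of open sets. For almost every $y\in P\cap O$, both sets $\{w\in P\cap O:\pm(\tau(w)-\tau(y))>0\}$ then have positive measure. For $w$ close to $y$, the point $z$ is on a fixed side of $w$, by continuity. For almost every such $w$, the side containing $y$ is given by the sign of $\tau(y)-\tau(w)$, which we are free to choose.
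\end{proof}

The next statement is where the Birkhoff attractor plays its role.

\begin{corollary}\label{c.long}
Let $\nu$ be an invariant measure on $K\cap\Lambda$. There exist $R>0$ and a set $P$ of good points with $\nu(P)>0$, such that each subcontinuum of $\tilde\Lambda^0$ of width at least $R$ straddles every point of $P$.
\end{corollary}

\begin{proof}
Leaves are null sets, so we can apply Lemma \ref{l.typical} to two points $y,z$ of the support of $\nu$. Small discs around $y$ and $z$ then lie on opposite sides of every point in a set $P$ of positive measure. Consider the two paths through these discs given by Lemma \ref{l.top}(2), and lift them through neighboring lifts of the discs. A sufficiently wide continuum in $\tilde\Lambda^0$ meets the images of both lifted paths under one integer translation. It can do so only inside the discs.
\end{proof}

\begin{proposition}\label{p.points}
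Let $T$ be an automorphism of a Lebesgue probability space $\Omega$. Let $\omega\mapsto X_\omega$ be a measurable family of continua in $\tilde K$ such that $g(X_\omega)$ is an integer translate of $X_{T\omega}$. Assume that for almost every $\omega$, the good points straddled by $X_\omega$ form a null set for every $g$-invariant measure on $K$. Then almost every $X_\omega$ is a point.
\end{proposition}

\begin{proof}
Call $y\in X_\omega$ \emph{stable} if it has a neighborhood in $X_\omega$ whose forward iterates have diameters tending to zero. The other points form compact sets $N_\omega$, which are measurable and equivariant.

Suppose that $N_\omega\neq\emptyset$ on a set of positive measure. Restrict $T$ to this invariant set. By the Krylov--Bogolyubov theorem for random compact sets \cite[Section 1.6]{Ar}, the skew product on $\{(\omega,y):y\in N_\omega\}$ has an invariant measure over the given measure on $\Omega$. Its image $\nu$ in $K$ is $g$-invariant. So we can choose a typical $\omega$ and $y\in N_\omega$ such that $y$ is good and satisfies Lemma \ref{l.typical} for $\nu$. Since $X_\omega$ straddles only a $\nu$-null set, that lemma gives $X_\omega\cap B(y,\rho/2)\subset W(y)$. Thus $y$ is stable, a contradiction.

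Hence, almost surely, all points of $X_\omega$ are stable. By compactness and connectedness, $\diam X_{T^n\omega}\to0$. Poincar\'e recurrence then gives $\diam X_\omega=0$.
\end{proof}

For an invariant measure on $K$, almost every $x$ has a Pesin stable manifold $\mathcal W^s(x)$. It is an immersed line in $\Sp$ whose compact arcs are contracted under forward iteration.

\begin{corollary}\label{c.walls}
Assume that $K$ meets $\Lambda$, and let $\nu$ be an invariant measure on $K$. Suppose that for almost every $x$, each branch of $\mathcal W^s(x)$ contained in $\Lambda^0$ is contained in $K$. Then for almost every $x$, both branches reach $\partial\A$.
\end{corollary}

\begin{proof}
Let $\gamma_x$ be the union of $\{x\}$ and the branches contained in $\Lambda^0$. If the closure of a lift $\tilde\gamma_x$ straddles $w$, then so does a compact arc of $\tilde\gamma_x$. By Proposition \ref{p.capture}, $w$ is then asymptotic to $x$. So the straddled points form a null set for all invariant measures.

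By Corollary \ref{c.long}, $\tilde\gamma_x$ is therefore bounded. Proposition \ref{p.points}, applied to its closure, gives $\gamma_x=\{x\}$ almost surely. Thus both branches of $x$ meet the complement of $\Lambda^0$, and both branches of $f^{-n}(x)$ leave $\A$ for all large $n$. We conclude by invariance of $\nu$.
\end{proof}

In this situation, the \emph{wall} $\mathcal W(x)$ is the arc of $\mathcal W^s(x)$ through $x$ which ends at the first points of $\partial\A$. We have $f(\mathcal W(x))\subset\mathcal W(f(x))$. Walls of non-asymptotic points are disjoint, and each lifted wall separates $\tilde\A$.

A \emph{band} is a set of positive measure, inside a small rectangle, whose walls have bounded length and meet the rectangle in one graph from bottom to top. Bands exist by countable exhaustion. Disjoint walls of a band are ordered from left to right. Of three such walls, lifted through the same lift of the rectangle, the middle one separates the other two.

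\section{Birkhoff attractors without periodic points}\label{s.irr}

\begin{proof}[Proof of Theorem \ref{t.irr}]
By Lemma \ref{l.neutral}, $\Lambda$ is neutral. By Ruelle's inequality, $f|_\Lambda$ has zero entropy. Let $\alpha$ be given by \eqref{e.rot}. Fix an invariant measure $\nu$ on $K:=\Lambda$, and let $R,P$ be given by Corollary \ref{c.long}. The first step uses the splitting argument of Kato \cite{Kato}.

\begin{claim}\label{cl.kato}
Some continuum $Y\subset\tilde\Lambda$ of width $R$ has all its forward iterates of width at most $2R+1$.
\end{claim}

\begin{proof}[Proof of the claim]
Continua of width $R$ exist in $\tilde\Lambda$, since $\hat\Lambda$ is connected. Modulo translations, they form a compact family. If the claim fails, there is thus $N_0$ such that each of them reaches a width larger than $2R+1$ within $N_0$ iterations. It then contains two continua of width $R$ at distance at least $1$.

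Repeating this $k$ times, we find $2^k$ points in a fixed compact set, any two of which are at distance at least $1$ at some time $n\leq kN_0$. Let $\varepsilon$ be small compared with the inverse of the Lipschitz constant of $f$. A fixed proportion of these points lie in a set of diameter $\varepsilon$. Consider the first time at which two of them are more than $\varepsilon$ apart: their projections to $\A$ are then also more than $\varepsilon$ apart. So $f|_\Lambda$ has positive entropy, a contradiction.
\end{proof}

\begin{claim}\label{cl.gen}
The set $\tilde\Lambda\cap\pi_1^{-1}([0,1])$ is contained in a continuum $X\subset\tilde\Lambda$ whose iterates $F^n(X)$, $n\in\Z$, have bounded widths.
\end{claim}

\begin{proof}[Proof of the claim]
The continuum $Y$ of Claim \ref{cl.kato} straddles each point of $P$. By Proposition \ref{p.capture}, the $Ca^{-10n}$-neighborhood of the projection of $g^n(Y)$ has measure at least $\nu(P)$. Let $Y_\infty$ be a Hausdorff limit of integer translates of $g^n(Y)$, as $n\to+\infty$. Its projection has positive measure, and all its iterates, forward and backward, have width at most $2R+1$.

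By recurrence, there are $k\geq1$ and $j\in\Z$ such that $G:=F^k-(j,0)$ satisfies $G(Y_\infty)\cap Y_\infty\neq\emptyset$. Since $k\alpha\neq j$, \eqref{e.rot} shows that $G^i(Y_\infty)$ tends to opposite ends of the strip as $i\to\pm\infty$. Together with the ends, these sets form a continuum. By Lemma \ref{l.top}(3), they cover $\tilde\Lambda$. We take for $X$ a long enough finite chain of them.
\end{proof}

By Claim \ref{cl.gen}, the function $\pi_1\circ F^n-\pi_1$ has bounded oscillation on $\tilde\Lambda$, uniformly in $n\in\Z$. Its $\nu$-average is $n\alpha$. This proves item 2.

We now construct $H$, in the spirit of Kuratowski's layers \cite{Ku} and of \cite{JK}. For $t\in\R$, set
\[
R_t:=\overline{\bigcup_{n,k\in\Z,\ n\alpha+k\geq t}\big(F^n(X)+(k,0)\big)}\,,\qquad L_t:=\overline{\tilde\Lambda\setminus R_t}\,.
\]
The map $F^n+(k,0)$ sends $R_t$ to $R_{t+n\alpha+k}$, and likewise for $L_t$. By item 2, there is $c>0$ such that
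\begin{equation}\label{e.half}
\tilde\Lambda\cap\{\pi_1\geq t+c\}\subset R_t\subset\{\pi_1\geq t-c\}\,.
\end{equation}
Since $X$ meets $X+(1,0)$, the set $R_t\cup\{+\infty\}$ is a continuum. Its complement in $\hat\Lambda$ is connected. Otherwise, split the complement into two open sets and add to $R_t\cup\{+\infty\}$ the one containing $-\infty$. This gives a proper subcontinuum containing both ends. So $L_t\cup\{-\infty\}$ is a continuum too.

If $t<t'$, then $L_t\cap R_{t'}=\emptyset$. Indeed, otherwise $L_t\cup R_{t'}=\tilde\Lambda$ by Lemma \ref{l.top}(3), and so $L_{t'}=L_t$. The monotone family $(L_t)$ would be constant on an interval. By equivariance and density of $\alpha\Z+\Z$, it would be constant on $\R$, which contradicts \eqref{e.half}.

Define $\tilde H(y):=\sup\{t:y\in R_t\}$. By what precedes,
\[
\{\tilde H\geq t\}=\bigcap_{t'<t}R_{t'}\,,\qquad\{\tilde H\leq t\}=\bigcap_{t'>t}L_{t'}\,.
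\]
These sets are closed, so $\tilde H$ is continuous. Together with the corresponding end, each is a continuum. By Lemma \ref{l.top}(3), the fibers of $\tilde H$ are continua. Finally, $\tilde H$ commutes with integer translations and $\tilde H\circ F=\tilde H+\alpha$. It induces the map $H$. The preimages of two half-circles decompose $\Lambda$, and item 1 follows.

For item 3, we apply Proposition \ref{p.points} to the continua $\tilde H^{-1}(\theta)$, $\theta\in[0,1)$, over the rotation by $N\alpha$. If $\tilde H^{-1}(\theta)$ straddles $w$, then Proposition \ref{p.capture} and the uniform continuity of $H$ give $H(w)=\theta$. Every $g$-invariant measure on $\Lambda$ projects to Lebesgue measure, so such points form a null set. Hence almost every fiber is a point.

For item 4, assume that $f$ has no periodic point. It suffices to show that each ergodic measure $\nu'$ is carried by $\Lambda$. The continuum $\Lambda^0$ is neutral, so Corollary \ref{c.walls} provides walls for $\nu'$. Suppose that $\nu'(\Lambda)=0$. By recurrence, almost every wall is disjoint from $\Lambda$. It therefore has both ends on one boundary circle, and cuts off a closed disc $D(x)$ from $\A$.

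We conclude with a fixed point argument of the kind used in \cite{CP}. Take a band in which all these discs lie on the same side of their walls. By ergodicity, there are $x$ in the band and $n\geq1$ with $\mathcal W(f^n(x))\subset D(x)\setminus\mathcal W(x)$. Let $\varrho\colon\A\to D(x)$ be a retraction sending the complement of $D(x)$ into $\mathcal W(x)$. By Brouwer's theorem, $\varrho\circ f^n$ fixes some $y\in D(x)$. If $f^n(y)\notin D(x)$, then $y\in\mathcal W(x)$, and so $f^n(y)\in D(x)$, which is absurd. Thus $y$ is periodic, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.surf}]
All iterates of $f$ have Lefschetz number zero, so they have trace $1$ on $H^1(S;\mathbb Q)$. Hence the only non-zero eigenvalue is $1$, and it is simple. The first \v Cech cohomology of the continuum $A:=\bigcap_nf^n(S)$ thus has rank one.

By duality, $\mathrm{int}(S)\setminus A$ is a surface of finite type, so its ends are annular. Adding to $A$ collars of the adjacent ends, we get a compact smooth surface $S'$. The set $A$ is a decreasing intersection of deformation retracts of $S'$, so $S'$ is an annulus. For large even $k$, the map $f^k$ sends $S$ into $\mathrm{int}(S')$, preserves orientation, and acts trivially on $H^1(S')\simeq\check H^1(A)$. Theorem \ref{t.irr} applies to $f^k|_{S'}$. Unique ergodicity of $f^k$ implies that of $f$.
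\end{proof}

\section{Cycles of periodic points}\label{s.cyc}

In this section, $f$ is $C^\infty$ and $g$ is any iterate of $f$. For mildly dissipative maps of the disc with zero entropy, cycles are excluded in \cite{CPT} by means of separating stable manifolds. In our setting, some cycles are compatible with zero entropy. To recognize the others, we record on which side of each invariant manifold the orbits pass.

\subsection{Branches and quadrants}

Near a vertex $p$, there are $C^1$ coordinates on a \emph{box} $[-\delta,\delta]^2$ in which
\begin{equation}\label{e.nf}
g(x,y)=(\varphi(x),c(x)y)\,,
\end{equation}
where $\varphi$ and $c$ are $C^1$, $\varphi'>0$ and $0<c<1$. This is due to Hartman \cite{Har} if $p$ is hyperbolic, and to Takens \cite{Ta} otherwise. By area contraction, if $\delta$ is small there is $\kappa>0$ with
\begin{equation}\label{e.kappa}
(\max c)\,(\max\varphi')^{1+\kappa}<1\,.
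\end{equation}

Suppose that $\varphi(x)>x$ for all small $x>0$. We then take $\delta$ so small that this holds on $(0,\delta]$. The forward iterates of the \emph{local branch} $(0,\delta]\times\{0\}$ form a ray $\Gamma\subset\Lambda^0$, called a \emph{branch} of $p$. The parts $\{x>0,\ \pm y>0\}$ of the box are its two \emph{quadrants}. The same definitions apply on the other side of $p$, after reversing $x$.

A quadrant $Q$ determines a side of its branch, and a half $\gamma_Q$ of the strong stable manifold of $p$. Distinct branches are disjoint. We write $\omega(\Gamma)$ for the set on which the far end of $\Gamma$ accumulates. We call $\Gamma$ \emph{self-accumulating} if it meets $\omega(\Gamma)$.

\begin{lemma}\label{l.box}
\begin{enumerate}
\item A point whose backward orbit eventually stays in a box is a vertex or lies on a branch.
\item The vertices and branches are covered by countably many points and arcs of $\Lambda^0$. Only finitely many branches are self-accumulating.
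\item Given $r>0$, only finitely many vertices are limits of points whose forward orbits have diameter at least $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first item follows from \eqref{e.nf}. The vertices form a compact set, which we cover by finitely many boxes. In each box, the fixed points lie on the horizontal axis, and the segment between the extreme ones is invariant. All their branches, except possibly the two outermost, are intervals of this segment. This gives the second item.

Among infinitely many vertices, three lie on an arbitrarily short piece of one axis. Forward orbits starting near the middle one remain between the other two, so they have small diameter. This gives the third item.
\end{proof}

\begin{definition}
Let $Q,Q'$ be quadrants, and let $\Gamma$ be the branch of $Q$. There is an \emph{edge} $Q\Rightarrow Q'$ if some point of $\Gamma$, on the vertical half-axis bounding $Q'$, is a limit of points of $Q'$ lying locally on $\Gamma$ or on its $Q$-side. We call it a \emph{contact point}. A \emph{cycle} is a closed path of edges through distinct quadrants.
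\end{definition}

We say that $\Gamma$ \emph{enters} $Q'$ if a compact arc of $\Gamma$ in $\overline{Q'}\setminus\{y=0\}$ meets both $\{x=0\}$ and $Q'$. There is then an edge to $Q'$ from both quadrants of $\Gamma$. Every edge is of one of three types:
\begin{itemize}
\item[(E)] $\Gamma$ enters $Q'$;
\item[(S)] $\Gamma=\gamma_{Q'}$ is a saddle connection;
\item[(T)] a compact arc of $\Gamma$ around the contact point lies in $\{x\leq0,\ y\neq0\}$ and contains a point with $x<0$.
\end{itemize}
Indeed, move the contact point close to the vertex by iteration, and follow $\Gamma$ from it. Either $\Gamma$ leaves the vertical axis, or it shares a fundamental domain with $\gamma_{Q'}$. In cases (S) and (T), $\Gamma$ is tangent to the axis at the contact point, and its $Q$-side faces $Q'$.

\subsection{Cycles which force entropy}

An \emph{entrance} of a quadrant $Q$ is a rectangle $\overline Q\cap\{|y|\geq\delta'\}$, with $\delta'>0$. Write a compact arc $I$ of the branch of $Q$ as $g^m(I_0\times\{0\})$, with $I_0\times\{0\}$ in the local branch. An arc \emph{follows $I$ at heights in $[h_0,h_1]$} if it is the image under $g^m$ of an arc which joins the two vertical sides of the rectangle $Q\cap\{x\in I_0,\ h_0\leq|y|\leq h_1\}$, inside this rectangle.

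\begin{lemma}\label{l.pass}
Let $Q_1\Rightarrow\dots\Rightarrow Q_k$, $k\geq1$, be a path of edges of type (S). Fix an entrance of $Q_1$ and a compact arc $I$ of the branch of $Q_k$. For every large $L$ there is $C$ such that, for all small $d>0$, there exist $N$ and $h_0>0$ with the following property. Every arc of the entrance joining $\{x=d\}$ to $\{x=Ld\}$ has two disjoint subarcs, each with an iterate of order at most $N$ which follows $I$ at heights in $[h_0,Cd^{1+\kappa}]$.
\end{lemma}

\begin{proof}
See Appendix \ref{app}.
\end{proof}

The gain from $d$ to $d^{1+\kappa}$ is the mechanism which creates horseshoes near one-sided homoclinic tangencies; see \cite{GS,HW}.

\begin{proposition}\label{p.entropy}
Consider a cycle of quadrants $Q_i$, with vertices $p_i$ and branches $\Gamma_i$. If $\Gamma_1$ meets $Q_1$ arbitrarily close to $p_1$, then $f$ has positive entropy.
\end{proposition}

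\begin{proof}
\begin{claim}
Some $\Gamma_i$ enters some $Q_j$.
\end{claim}

\begin{proof}[Proof of the claim]
Assume not. Form a closed curve $J$ by following each $\Gamma_i$ from $p_i$ to the contact point, then the vertical axis to $p_{i+1}$. Choose $w\in\Gamma_1\cap Q_1$ in a small disc around $p_1$ in which $J$ consists of half-axes. Let $J_1$ be the closed curve made of the arc $\Gamma_1[p_1,w]$ and the straight segment from $w$ to $p_1$.

Push $J$ slightly to a curve $J'$. Along $\Gamma_i$ we push to the $Q_i$-side, and along the next vertical axis and corner we push into $Q_{i+1}$. These choices agree at the contact points, since all edges are of type (S) or (T).

For a small push, $J'$ avoids the compact arc $\Gamma_1[p_1,w]$. Along the branches, this holds because branches are injective and pairwise disjoint. Along the vertical axes, it holds because $\Gamma_1$ enters no $Q_j$. On the other hand, $J'$ crosses the straight segment exactly once, in the corner of $Q_1$. Two closed curves of the sphere cannot have intersection number one.
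\end{proof}

By the claim, we obtain a cycle, possibly shorter, with an edge of type (E). Renumber it so that this edge ends at $Q_1$. Cut the cycle at the edges which are not of type (S). For each of these edges, let $I$ be the arc appearing in the description of its type. After iterating, we may assume that $I$ is interior to the box. Choose an entrance of the target quadrant with $|y|>\delta'$ on $I$. We apply Lemma \ref{l.pass} to each piece of the cycle, with a common $L$.

Call \emph{$d$-arc} an arc of an entrance which joins $\{x=d\}$ to $\{x=Ld\}$. Let $d$ be small, and consider an arc following $I$ at heights in $[h_0,Cd^{1+\kappa}]$.
\begin{itemize}
\item[--] At an edge of type (T), it has a point with $x<0$. Above the contact point, it has a point with $x\geq h_0/C'$, where $C'$ is a constant. So it contains a $d'$-arc, for some $d'\leq d$ depending only on $d$.
\item[--] At an edge of type (E), it has a point with $x\leq C'd^{1+\kappa}<d$, and a point where $x$ exceeds a fixed positive number. So it contains a $d'$-arc for every $d'\geq d$ below a fixed threshold.
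\end{itemize}

Start in $Q_1$ with a small $d_1$ and go around the cycle, never increasing $d$. At the last edge, which is of type (E), we can return to the value $d_1$. Hence the $d_1$-arcs of $Q_1$ satisfy the assumptions of Lemma \ref{l.growth}.
\end{proof}

\subsection{From returning orbits to cycles}

Let $Q$ be a quadrant with vertex $p$. A \emph{return} to $Q$ is a sequence of orbit segments which leave the box and whose two ends tend to $p$. We ask that they end in $Q$, and start in $Q$ or on its local branch. Passing to a subsequence, we assume that they have a Hausdorff \emph{limit}. This limit is compact, invariant, and contained in the Birkhoff class of $p$.

\begin{remark}\label{r.return}
Let $z_j$ be points which are not vertices and lie on no branch. Suppose that their $\alpha$-limit sets come arbitrarily close to a vertex $p$. Then their backward orbits contain a return at $p$. Indeed, by Lemma \ref{l.box}(1), each orbit makes infinitely many visits near $p$, separated by exits from the box. By \eqref{e.nf}, for large $j$ these visits take place in quadrants of $p$, and two of them use the same quadrant.
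\end{remark}

\begin{lemma}\label{l.extract}
Let $Y$ be a compact invariant set containing a return with limit $K$. Assume that every positively or negatively recurrent point of $K$ is a vertex. Then there is a cycle with vertices in $K$, whose branches meet $Y$, and whose quadrants meet $Y$ arbitrarily close to their vertices.
\end{lemma}

\begin{proof}
Each point of the return later travels along a fixed local branch. So $K$ has finitely many vertices, by Lemma \ref{l.box}(3). By a diagonal argument, the subsets of $K$ which are limits of returns contained in $Y$ form a closed family. By Zorn's lemma, we may assume that $K$ is minimal in this family. Let $Q_0$ be the quadrant of the corresponding return.

Every $z\in K$ is then a vertex or lies on a branch. Suppose not. The set $\alpha(z)$ contains a minimal set, hence a vertex. By Remark \ref{r.return}, it contains the limit of a return. By minimality, $\alpha(z)=K\ni z$. So $z$ is negatively recurrent, a contradiction.

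Let $\mathcal Q$ be the finite set of quadrants which the segments visit arbitrarily close to their vertices. It contains $Q_0$. It suffices to show that each $Q'\in\mathcal Q$ receives an edge from some $Q\in\mathcal Q$.

Take such visits to $Q'$, using the final ones if $Q'=Q_0$. Follow them backward to the top or bottom of the box. Along a subsequence, we get points of $Q'$ on the segments which converge to a non-fixed point $z\in K$ of the vertical axis. This point lies on a branch $\Gamma$. For each fixed $m$, the $m$-th preimages of our points eventually belong to the segments, because the initial points tend to a vertex. For $m$ large, these preimages are close to the local branch of $\Gamma$. Along a further subsequence, there are two cases.
\begin{itemize}
\item[--] They lie in a quadrant $Q$ of $\Gamma$. Letting $m$ grow shows that $Q\in\mathcal Q$, and we have $Q\Rightarrow Q'$.
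\item[--] They lie on the local branch. Then so do the initial points of the segments. Thus $\Gamma$ is the branch of $Q_0$, and $Q_0\Rightarrow Q'$.\qedhere
\end{itemize}
\end{proof}

\section{Indecomposable Birkhoff attractors}\label{s.ind}

In this section, $f$ is a $C^\infty$ dissipative map with zero entropy.

\subsection{Minimal sets of irrational type}

\begin{proposition}\label{p.noirr}
If $\Lambda$ contains a periodic point, then no minimal subset of $\Lambda$ is of irrational type.
\end{proposition}

\begin{proof}
Let $M\subset\Lambda$ be such a set. We freely replace $f$ by an iterate $g$, and $M$ by a minimal subset.

For three fixed points, $\rot(z_0,z_1)+\rot(z_1,z_2)=\rot(z_0,z_2)$. To see this, integrate the forms $d\arg\frac{u-z_i}{u-z_j}$ along an isotopy fixing the three points. We deduce that there are a fixed point $z\in\Lambda^0$ and a source $s\in\{s^\pm\}$ such that $\rot(z,s)$ is irrational and $z$ is in the closure of the basin of $s$.
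\begin{itemize}
\item[--] If $\rot(s^-,s^+)$ is irrational, take $z\in\Lambda$. It is in the closure of both basins, and one of the numbers $\rot(z,s^\pm)$ is irrational.
\item[--] Otherwise, one of the points $z_0,z_1$ of Theorem \ref{t.LT}(3) is a point $z$ for which both numbers $\rot(z,s^\pm)$ are irrational. It lies in the closure of one of the basins.
\end{itemize}
We may assume that $z$ is a sink or a vertex.

\begin{claim}
There is an open disc $B\ni z$ whose forward orbit $V$ has closure disjoint from $M$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $O$ be a small disc around $x\in M$, and choose $k\geq1$ with $g^k(O)\cap O\neq\emptyset$. The connected open set $\bigcup_{j\geq0}g^{jk}(O)$ separates $z$ from $s$, since otherwise the recurrent point $x$ would have a rational rotation number. The backward orbit of any disc around $z$ is connected and accumulates on $s$. These two sets therefore meet, and $x\to z$.

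We cannot have $z\to x$. This is clear if $z$ is a sink, and follows from Corollary \ref{c.class} otherwise. So $x\notin\overline V$ for $B$ small. By minimality, $\overline V\cap M=\emptyset$.
\end{proof}

Let $X$ be the maximal invariant subset of $\Lambda^0\setminus B$. It avoids an arc from $z$ to $s$. So its components have uniformly bounded lifts to the universal cover of $\Sp\setminus\{z,s\}$. Let $K$ be the union of the components which meet $M$. It is compact and invariant, and all its points have the irrational rotation number of $M$. Hence $K$ has no periodic point and no periodic component. In particular, $K$ is neutral.

Let $\nu$ be a $g$-ergodic measure on $M$. By the claim, stable manifolds of points of $M$ avoid $V$. So their branches contained in $\Lambda^0$ lie in $K$. By Corollary \ref{c.walls}, $\nu$ has walls, and they avoid $V$.

Fix a band and lift its walls. Each component of $\tilde V$ contains a lift of $z$. The walls have bounded length, so these lifts occupy only finitely many positions relative to them. After restricting the band, we may assume that no component of $\tilde V$ lies between two of its walls. Choose disjoint walls $\mathcal W_1<\dots<\mathcal W_6$ of the band, with positive measure between consecutive ones. Let $\mathcal F$ be the family of arcs of $\tilde\A$ which, up to integer translation, meet both $\mathcal W_i$ and $\mathcal W_{i+1}$ for some $i\in\{1,2,4,5\}$.

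\begin{claim}
There is $n_0$ such that $g^n(Y)$ meets $\tilde V$, for all $Y\in\mathcal F$ and $n\geq n_0$.
\end{claim}

\begin{proof}[Proof of the claim]
Fix $i$. Choose $w$ and $k\geq1$ such that $w$ and $g^k(w)$ belong to the band, with walls between $\mathcal W_i$ and $\mathcal W_{i+1}$. Every arc of index $i$ meets these two walls.

If the claim fails, there are such arcs $Y_n$ whose first $2n$ iterates avoid $\tilde B$. A Hausdorff limit of the projections of $g^n(Y_n)$ is a continuum in $X$. It contains a point $w'\in M$ together with $g^k(w')$. So $K$ has a periodic component, a contradiction.
\end{proof}

For each $i$, ergodicity gives $n\geq n_0$ and a point of the band between $\mathcal W_i$ and $\mathcal W_{i+1}$ whose $n$-th iterate is in the band between $\mathcal W_3$ and $\mathcal W_4$. Let $Y\in\mathcal F$ have index $i$. A translate of $g^n(Y)$ then joins $\tilde V$ to a wall between $\mathcal W_3$ and $\mathcal W_4$. It crosses $\mathcal W_1,\mathcal W_2,\mathcal W_3$, or it crosses $\mathcal W_4,\mathcal W_5,\mathcal W_6$. In both cases it contains two arcs of $\mathcal F$ with disjoint interiors. Lemma \ref{l.growth} gives positive entropy, a contradiction.
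\end{proof}

\subsection{Proof of Theorem \ref{t.ind}}

Item 2 follows from Proposition \ref{p.noirr} and Theorem \ref{t.LT}(3).

For item 1, suppose that $Z\subset\Lambda$ is an indecomposable continuum, invariant under an iterate $g$. Then $\Lambda$ has a periodic point. If $Z=\Lambda$, this follows from Theorem \ref{t.irr}. Otherwise $Z$ does not separate the sphere, and it contains a fixed point of $g$ by the Cartwright--Littlewood theorem \cite{CL}. So Proposition \ref{p.noirr} applies to $g$.

\begin{claim}\label{cl.expl}
After replacing $g$ by an iterate, there is a vertex $p\in Z$ such that $p\to z$ for all $z\in Z$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $E$ be the set of points $y\in Z$ with the following property: for each closed disc $B$ around $y$, some Hausdorff limit of $g^n(B)$, as $n\to+\infty$, contains $Z$. This set is closed and invariant, and it does not change if $g$ is replaced by an iterate.

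It is not empty. Otherwise, cover $Z$ by finitely many discs which fail the property. Along a common subsequence, their iterates converge to subcontinua of $\Lambda^0$. These cover $Z$, and none contains it. By Lemma \ref{l.top}(1), $Z$ is then a finite union of proper subcontinua, which is impossible.

Let $M\subset E$ be a minimal set. It is not infinitely renormalizable. Otherwise, $M$ would be covered by at least two disjoint, cyclically permuted open discs. Every limit of iterates of a small disc would lie in the closure of one of them, and would miss a point of $M$.

So $M$ is the orbit of a periodic point $p$. As $p\in E$, it is not a sink.
\end{proof}

Let $\mathcal B$ be the Birkhoff class of $p$. Keeping $\mathcal B$ fixed, we replace $g$ by the iterate given by Corollary \ref{c.class}. Lemma \ref{l.extract} then applies to each return at a vertex of $\mathcal B$, and gives a cycle with vertices in $\mathcal B$.

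\begin{claim}\label{cl.ret}
The set $Z$ contains a return at a vertex of $\mathcal B$.
\end{claim}

\begin{proof}[Proof of the claim]
By Lemma \ref{l.top}(1), an arc of $\Lambda^0$ meets $Z$ in at most two arcs or points, which are nowhere dense in $Z$. By Lemma \ref{l.box}(2) and Baire's theorem, $p$ is a limit of points $z_j\in Z$ which are not vertices and lie on no branch.

Let $K\subset Z$ be a Hausdorff limit of the sets $\alpha(z_j)$. Each $y\in K$ satisfies $y\to p$, and $p\to y$ by Claim \ref{cl.expl}. So $K\subset\mathcal B$, and a minimal subset of $K$ is a vertex. We conclude by Remark \ref{r.return}.
\end{proof}

Note that a branch which meets an invariant subcontinuum $Y\subset\Lambda^0$ is contained in it. Indeed, an arc of the branch through three consecutive iterates of a common point meets $Y$ in at most two components. So $Y$ contains a fundamental domain of the branch.

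\begin{claim}\label{cl.self}
If the branches of a cycle lie in $Z$, then one of them is self-accumulating.
\end{claim}

\begin{proof}[Proof of the claim]
Removing repetitions, we get distinct branches $\Gamma_1,\dots,\Gamma_r$ such that $\omega(\Gamma_i)$ contains the vertex of $\Gamma_{i+1}$, with indices modulo $r$. Each $\omega(\Gamma_i)$ is an invariant continuum. Suppose that no $\Gamma_i$ is self-accumulating. Then the relation $\Gamma_j\subset\omega(\Gamma_i)$ is a strict partial order. So one branch, say $\Gamma_1$, is disjoint from all the sets $\omega(\Gamma_i)$.

Let $X:=\bigcup_i\overline{\Gamma_i}$, and let $I$ be an open arc with closure in $\Gamma_1$. Then $I$ is open in $X$. Moreover, $X\setminus I$ is a continuum, which meets $\overline I$ in its two ends. By Lemma \ref{l.top}(1), $X\supset\Lambda$, so $X=Z$. Thus $\overline I$ is a proper subcontinuum of $Z$ with non-empty interior, a contradiction.
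\end{proof}

By Claim \ref{cl.ret}, Lemma \ref{l.extract} and Claim \ref{cl.self}, $Z$ contains a self-accumulating branch with vertex in $\mathcal B$. There are finitely many such branches. Choose one, $\Gamma$, whose closure $Y$ is minimal.

Points far along $\Gamma$ converge to a point of its local branch without lying on it. Their backward orbits pass closer and closer to the vertex through a quadrant, leave the box, and finally tend to the vertex along the local branch. So $Y$ contains a return.

Lemma \ref{l.extract} gives a cycle with vertices in $\mathcal B$, whose branches lie in $Y$, and whose quadrants meet $Y$ arbitrarily close to their vertices. By Claim \ref{cl.self}, one of these branches is self-accumulating. By minimality, it is dense in $Y$. It therefore meets its own quadrant arbitrarily close to the vertex. Proposition \ref{p.entropy} gives positive entropy, and this contradiction completes the proof.\qed

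\appendix
\section{Proofs of Lemma \ref{l.charts} and Lemma \ref{l.pass}}\label{app}

\begin{proof}[Proof of Lemma \ref{l.charts}]
Choose measurably a vector $v$ as in the definition of a good point. Set $A_n:=\|Dg^n(w)v\|\in[a^{-n},a^n]$. At $g^n(w)$, use the direct orthonormal frame whose first vector is $Dg^n(w)v/A_n$. In these frames,
\[
Dg(g^n(w))=\begin{bmatrix}a_n&c_n\\0&d_n\end{bmatrix},\qquad a_n=\frac{A_{n+1}}{A_n}\,,\qquad 0<a_nd_n\leq a^{-200}.
\]
The ratios $c_n/a_n$ are uniformly bounded. Moreover, for $m\geq n$,
\[
\prod_{j=n}^{m-1}\frac{d_j}{a_j}\leq a^{-200(m-n)}\Big(\frac{A_n}{A_m}\Big)^2\leq a^{-198(m-n)}a^{4n}.
\]
Hence the numbers $\sigma_n:=-\sum_{m\geq n}\frac{c_m}{a_m}\prod_{j=n}^{m-1}\frac{d_j}{a_j}$ satisfy $|\sigma_n|\leq Ca^{4n}$ and $a_n\sigma_n+c_n=d_n\sigma_{n+1}$.

Consider the affine coordinates centered at $g^n(w)$ given by
\[
\Phi_n(u_1,u_2):=a^{15n}\Big(\frac{u_1-\sigma_nu_2}{A_n},\,A_nu_2\Big)\,.
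\]
We have $\det\Phi_n=a^{30n}$, $\|\Phi_n\|\leq Ca^{20n}$ and $\|\Phi_n^{-1}\|\leq Ca^{-10n}$. The maps $\Phi_{n+1}\circ g\circ\Phi_n^{-1}$ are thus defined on a fixed ball. Their linear parts are $\mathrm{diag}(a^{15},a^{15}a_nd_n)$, where $a^{15}a_nd_n\leq a^{-185}$. Their second derivatives are bounded by a constant times $\|\Phi_{n+1}\|\,\|\Phi_n^{-1}\|^2$, hence uniformly.

This is a uniformly hyperbolic sequence of maps. By the Hadamard--Perron theorem \cite[Theorem 6.2.8]{KH}, it has invariant stable $C^1$ curves $\xi=\psi_n(\eta)$, $|\eta|\leq\delta$. Their slopes tend uniformly to zero with $\delta$. Replace $\xi$ by $\xi-\psi_n(\eta)$, which preserves area. The maps now preserve the axis $\{\xi=0\}$. For small $\delta$, they are as $C^1$-close as we wish to their linear parts. Since $2a^{15}\leq a^{16}$, all the assertions follow.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.pass}]
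First consider one quadrant. Choose an increasing homeomorphism $\tau\colon(0,\delta]\to(-\infty,0]$ with $\tau\circ\varphi=\tau+1$ wherever this makes sense. Let $(x,y)$ be a point of an entrance, with $x>0$ small. Let $T$ be the first time at which $\tau(\varphi^T(x))>-1$, and let
\[
h:=|y|\prod_{j<T}c(\varphi^j(x))
\]
be the exit height. Since $(\max\varphi')^Tx$ is bounded below, \eqref{e.kappa} gives $h\leq Cx^{1+\kappa}$.

Now take two such points, with $x_1<x_2$, and set $\ell:=T_1-T_2$. We have $(\max\varphi')^{\ell+1}\geq x_2/x_1$. The points $\varphi^\ell(x_1)$ and $x_2$ are within one fundamental interval of each other. So the distances between their successive iterates have bounded sum. As $\log c$ is Lipschitz, we get $h_1/h_2\leq C(\max c)^\ell$. Therefore, both $T_1-T_2$ and $h_2/h_1$ tend to infinity with $x_2/x_1$, uniformly for small $x_2$.

Along an edge of type (S), a fixed iterate of $g$ sends the exit point to a fixed entrance of the next quadrant, with abscissa comparable to $h$. So these estimates propagate along the path.

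We may assume that our arc lies in $\{d\leq x\leq Ld\}$. For a point $w$ of the arc, let $n(w)$ be its exit time from $Q_k$, and let $\tau$ refer to $Q_k$. The function
\[
t(w):=\tau\big(x(g^{n(w)}(w))\big)-n(w)
\]
is continuous on the arc. By the above, the difference between its values at the two ends tends to infinity with $L$, uniformly for small $d$.

For $L$ large, there are thus two disjoint subarcs and integers $n_1,n_2$ such that $t+n_i$ ranges exactly over $\tau(I_0)$ on the $i$-th subarc. Its image under $g^{n_i+m}$ follows $I$, at heights at most $Cd^{1+\kappa}$. For fixed $d$, compactness bounds the times from above and the heights from below.
\end{proof}

\end{document}
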